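# The classification of invariant Stein domains in Stein symmetric spaces and a tube theorem for semisimple groups

Claude

*Autonomous unpublished manuscript*

### Abstract

We classify the $G$-invariant Stein domains in the complexification of an arbitrary semisimple symmetric space $G/H$, and show that every invariant domain there has a schlicht envelope of holomorphy. We also prove that the schlichtness statement of Bochner's tube theorem holds for a semisimple group $G\subseteq G_{\mathbb C}$ exactly when $G$ has no Hermitian factor.

## Introduction

Let $G$ be a real form of a simply connected complex semisimple group $G_{\mathbb C}$, with maximal compact subgroup $K$. A semisimple symmetric space $G/H$ has a Stein complexification $Z=G_{\mathbb C}/H_{\mathbb C}$. Which $G$-invariant domains in $Z$ are Stein, and what are the envelopes of holomorphy of the others? For compact $G$ the answer is due to Lassalle [La78]. For non-compact $G$ (cf. [Gi98]) and irreducible $Z$, three families of examples are known. Precise definitions are given in Section 3.

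Suppose first that $Z$ contains a Riemannian symmetric orbit $Gx=G/K$. Akhiezer and Gindikin [AkGi90] attached to it the *crown*
$$\Xi=G\exp(i\Omega)x,\qquad \Omega=\{X\in\mathfrak a: |\alpha(X)|<\tfrac\pi2\text{ for all restricted roots }\alpha\}.$$
The crown is Stein ([Hu02], [BHH03]). Gindikin and Krötz [GiKr02] deduced from their complex convexity theorem that $\Xi(\omega)=G\exp(i\omega)x$ is Stein for every open convex Weyl group invariant $\omega\subseteq\Omega$.

Secondly, if $G/K$ is Hermitian, there are two larger Stein domains $\Xi^\pm$, which are affine bundles over $G/K$ ([KrOp08], [Kr08]).

Thirdly, a compactly causal symmetric orbit $Gx$ is the edge of Ol'shanskiĭ-type domains $G\exp(i\omega)x$. Here $\omega$ is a convex subset of a cone $C_{\max}$ and is stable under a smaller cone $C_{\min}$ ([Ne98], [Ne99]).

The following was known in the converse direction.

- Neeb determined the invariant Stein subdomains of the Ol'shanskiĭ-type domains ([Ne98], [Ne99]).
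- Levi cones restrict the generic orbits that can lie in the boundary of an invariant Stein domain ([FeGe98], [Ge02], [Mi09]).
- Geatti and Iannuzzi solved both problems for $G_{\mathbb C}/K_{\mathbb C}$ in rank one [GeIa08].
- They later solved both problems for subdomains of $\Xi^\pm$ [GeIa13].

It is suggested in [GeIa13] that in every rank all but finitely many invariant Stein domains of $G_{\mathbb C}/K_{\mathbb C}$ lie in a crown or in an Ol'shanskiĭ-type domain. Levi cones of generic orbits do not decide this, since a boundary may consist of non-generic orbits only.

We approach the problem through left invariant domains in the group $G_{\mathbb C}$. The model is the following classical result.

**Theorem.** (Bochner) *The envelope of holomorphy of an $\mathbb R^n$-invariant domain in $\mathbb C^n$ is schlicht and has convex base.*

Schlichtness persists for compact groups ([Rt70], [CoLo86]) and for products of compact and simply connected nilpotent groups [CIT00]. For non-compact simple groups the only positive result we know assumes rank one and additional right $K$-invariance [GeIa08]. The same paper contains a non-schlicht equivariant Stein Riemann domain for $\mathrm{SL}(2,\mathbb R)$, due to Oeljeklaus. Our first result is:

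**Theorem A.** (Tube Theorem) *The following are equivalent:*

*(a) $G$ has no Hermitian factor.*

*(b) Every $G$-equivariant Stein Riemann domain over $G_{\mathbb C}$ is schlicht.*

*(c) Every left $G$-invariant domain in $G_{\mathbb C}$ has a schlicht envelope of holomorphy.*

*If $G$ is simple and not Hermitian, then any two points of the base $G\backslash D$ of an invariant Stein domain $D\neq G_{\mathbb C}$ are joined in $G\backslash D$ by exactly one geodesic.*

Our second result says that the three families above are complete.

**Theorem B.** *Let $Z$ be the complexification of a semisimple symmetric space.*

*(i) If $Z$ is irreducible and $G$ is non-compact, then the $G$-invariant Stein domains other than $Z$ are exactly the domains $\Xi(\omega)$ and $\Xi^\pm$ attached to Riemannian orbits and the Ol'shanskiĭ-type domains attached to compactly causal orbits.*

*(ii) For arbitrary $Z$, every $G$-invariant domain in $Z$ has a schlicht envelope of holomorphy.*

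Thus for an irreducible non-Hermitian $G/K$ the domains of [GiKr02] are the only proper invariant Stein domains. For a non-compact simple group, every proper bi-invariant Stein domain in $G_{\mathbb C}$ lies in a translate of an Ol'shanskiĭ semigroup. Theorem 4.1 also covers reducible spaces and Riemann domains.

The proofs make no use of the structure of non-generic orbits. They rest on two propagation principles for a left invariant Stein domain over $G_{\mathbb C}$. If it contains one complex one-parameter orbit of right translations, then the corresponding vector field is complete. If it contains an open family of imaginary half-lines, then it is stable under the corresponding semigroup. The first principle is in the spirit of Hirschowitz [Hi75]. We also use Loeb's geodesic convexity of invariant plurisubharmonic functions and his minimum principle [Lo85].

## 1. Notation

Throughout, $G_{\mathbb C}$ is a connected, simply connected complex semisimple group with an antiholomorphic involution $g\mapsto\bar g$. Its fixed group $G$ is connected. We write $B$ for the Killing form of $\mathfrak g_{\mathbb C}$. A Cartan involution $\theta$ of $\mathfrak g$ is extended complex linearly. It gives $\mathfrak g=\mathfrak k\oplus\mathfrak p$ and $G=K\exp\mathfrak p$.

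A simple $\mathfrak g$ is *Hermitian* if $\mathfrak k$ has non-trivial center. In this case $\mathfrak p_{\mathbb C}=\mathfrak p^+\oplus\mathfrak p^-$, where a central element $J\in\mathfrak k$ acts by $\pm i$ on $\mathfrak p^\pm$. The space $\mathfrak p^+$ is an open cell in $G_{\mathbb C}/K_{\mathbb C}\exp\mathfrak p^-$, and $\mathcal D=G\cdot0$ is a bounded convex domain in it. The element $\exp(itJ)$ acts on $\mathfrak p^+$ by $e^{-t}$. If $\mathfrak g$ has no Hermitian factor, then $K$ fixes no non-zero vector of $\mathfrak g$.

Let $L\subseteq G_{\mathbb C}$ be a closed connected complex subgroup. A *$G$-domain* over $G_{\mathbb C}/L$ is a connected complex $G$-manifold $Y$ with an equivariant local biholomorphism $\pi:Y\to G_{\mathbb C}/L$. It is *schlicht* if $\pi$ is injective. The envelope of holomorphy of an invariant domain $D$ in a Stein space $G_{\mathbb C}/L$ is a Stein $G$-domain containing $D$ equivariantly ([Ro63], [GeIa08, Sect. 2]). For a Stein $G$-domain $Y$, the pull-back
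$$P=\{(y,g)\in Y\times G_{\mathbb C}:\pi(y)=gL\}\tag{1.1}$$
is a Stein $G$-domain over $G_{\mathbb C}$ with a right action of $L$, and $Y=P/L$.

For $X\in\mathfrak g$ and $y\in Y$, let $e^{iX}y$ be the endpoint of the lift, starting at $y$, of the path $\exp(itX)\pi(y)$, $0\le t\le1$, if this lift exists. For a domain $p:P\to G_{\mathbb C}$ and $V\in\mathfrak g_{\mathbb C}$, define $ye^V$ in the same way from $p(y)\exp(tV)$. Both expressions are defined on open sets and are continuous there.

We abbreviate plurisubharmonic by psh, and allow the function $-\infty$. Two tools will be needed.

*Continuity principle.* Let $c_s(\lambda)$, $0\le s\le1$, $|\lambda|\le1$, be a continuous family of analytic discs, with a given lift of $c_0$ to a Stein Riemann domain. If the paths $s\mapsto c_s(\lambda)$ lift for $|\lambda|=1$, then they lift for all $\lambda$.

*Minimum principle* [Lo85]. Let $S$ be a connected compact group, $O\subseteq\mathbb C^n$ a ball, and $\psi$ a right $S$-invariant psh function on $O\times S_{\mathbb C}$. Then $\inf_{s\in S_{\mathbb C}}\psi(\cdot,s)$ is psh.

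## 2. The tube theorem

**Theorem 2.1.** *Assume that $G$ has no Hermitian factor.*

*(i) Every Stein $G$-domain over $G_{\mathbb C}/L$ is schlicht.*

*Assume moreover that $G$ is simple and that $D\neq G_{\mathbb C}$ is a left invariant Stein domain in $G_{\mathbb C}$.*

*(ii) For $y\in D$ put $U(y)=\{X\in\mathfrak g:\exp(i[0,1]X)y\subseteq D\}$. Then $G\times U(y)\to D$, $(g,X)\mapsto g\exp(iX)y$, is a diffeomorphism.*

*(iii) If $S\subseteq G_{\mathbb C}$ is a compact subgroup with $DS=D$, then $ySy^{-1}\subseteq G$ for some $y\in D$.*

We prepare the proof by some lemmas that hold for every $G$. Let $p:P\to G_{\mathbb C}$ be a Stein $G$-domain, and fix a Hermitian norm on $\mathfrak g_{\mathbb C}$. For $V\in\mathfrak g_{\mathbb C}$ and $N\in\mathfrak g$ put
$$R_V(y)=\sup\{r: ye^{\zeta V}\text{ exists for }|\zeta|<r\},\qquad T_N(y)=\sup\{t>0:e^{itN}y\text{ exists}\},$$
$$\psi_V=-\log R_V,\qquad \varphi=\sup_{|V|=1}\psi_V .$$
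The functions $\psi_V$ and $\varphi$ are $G$-invariant.

**Lemma 2.2.** *The functions $\psi_V$, $\varphi$ and $-T_N$ are psh.*

**Proof.** Both $R_V(y)$ and $T_N(y)$ are lower semicontinuous, the first jointly in $(V,y)$. Hence all three functions are upper semicontinuous. Let $y(\lambda)$ be an analytic disc in $P$ and $h$ a polynomial.

Suppose that $|e^{h(\lambda)}|<R_V(y(\lambda))$ for $|\lambda|=1$. Apply the continuity principle to the discs $p(y(\lambda))\exp(s\zeta e^{h(\lambda)}V)$, for each $|\zeta|\le1$. It gives $|e^{h(0)}|\le R_V(y(0))$.

Suppose that $0<\operatorname{Re}h(\lambda)<T_N(y(\lambda))$ for $|\lambda|=1$. Apply the principle to $\exp(ish(\lambda)N)p(y(\lambda))$. The imaginary part of $h$ does not affect lifting, because $G$ acts on $P$. We get $\operatorname{Re}h(0)\le T_N(y(0))$.

These inequalities give the sub-mean value property for $\psi_V$ and $-T_N$. It follows for $\varphi$ by taking the supremum. ∎

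Put $U(y)=\{X\in\mathfrak g:e^{iX}y\text{ exists}\}$ and $U_c(y)=\{X\in U(y):\varphi(e^{iX}y)\le c\}$.

**Lemma 2.3.** *Let $y\in P$ and let $\psi$ be a $G$-invariant psh function on $P$.*

*(i) Either $\psi\equiv-\infty$, or $\psi$ is finite and continuous. If $|V_n|=1$, $y_n\to y$ and $\psi_{V_n}(y_n)\to-\infty$, then $\psi_{V_n}\to-\infty$ uniformly near $y$.*

*(ii) For real $c\ge\varphi(y)$, the set $U_c(y)$ is star-shaped and closed in $\mathfrak g$.*

*(iii) If $\mathfrak c\subseteq\mathfrak g$ is abelian, then $U(y)\cap\mathfrak c$ is convex, and $X\mapsto\psi(e^{iX}y)$ is convex on it.*

**Proof.** The map $X'+iX\mapsto\exp(X')e^{iX}y$ is holomorphic on the tube over $U(y)\cap\mathfrak c$. The pull-back of $\psi$ is psh and independent of $X'$, so it is locally convex in $X$. In particular, $\psi$ is convex along every curve $e^{itX}y$.

(i) Choose $r>0$ and a neighborhood $O$ of $y$ with two properties. First, $e^{iX}y'$ exists and stays in a fixed compact set for $y'\in O$ and $|X|\le r$. Second, any $y',y''\in O$ satisfy $y''\in Ge^{iX}y'$ with $|X|\le r/2$, where $X\to0$ as $y',y''\to y$. Let $M$ be an upper bound for $\psi$ on the compact set. Convexity gives
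$$\psi(y'')\le(1-s)\psi(y')+sM,\qquad s=|X|/r.$$
All assertions follow from this. For the last one, note that $\psi_{V_n}\le\varphi$, so $M$ can be chosen independently of $n$.

(ii) Convexity shows that $U_c(y)$ is star-shaped. Let $X_n\to X$ with $X_n\in U_c(y)$. By (i), $\varphi(e^{itX}y)\le c$ for all $t\in[0,1]$ for which this point exists. Now $\exp(itX)p(y)=p(y)\exp(tV)$ with $V=i\operatorname{Ad}(p(y))^{-1}X$. Hence the lift can be continued beyond each such $t$ by a fixed amount. So it reaches $t=1$.

(iii) Let $X_0,X_1\in U_c(y)\cap\mathfrak c$ with $c\ge\varphi(y)$. As long as the triangle $s\cdot\operatorname{conv}\{0,X_0,X_1\}$, $0\le s\le1$, lies in $U(y)$, it lies in $U_c(y)$ by local convexity. By (ii), the set of such $s$ is closed as well as open. ∎

**Lemma 2.4.** *Let $c_n\to c$ be uniformly convergent paths $[0,1]\to G_{\mathbb C}$ starting at $\mathbf 1$, and let $O$ be a neighborhood of $y\in P$. If $c_n(t)p(y')$ lifts from $y'$ for all $y'\in O$ and all large $n$, then $c(t)p(y)$ lifts from $y$. The same holds for right multiplication.*

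**Proof.** For large $n$ we have $c(t)p(y)=c_n(t)p(y(t))$, where $y(t)$ is a path in $O$ starting at $y$. Take the lift starting at $y(t)$ and evaluate it at time $t$. This is the required lift. ∎

We define
$$\mathfrak l=\{V\in\mathfrak g_{\mathbb C}:R_V\equiv\infty\},\qquad\mathcal C=\{N\in\mathfrak g:T_N\equiv\infty\}.$$

**Lemma 2.5.** *(i) The set $\mathfrak l$ is a complex subalgebra. If the curve $\exp(\zeta V)p(y)$, $\zeta\in\mathbb C$, lifts through a single point $y$, then $\operatorname{Ad}(p(y))^{-1}V\in\mathfrak l$.*

*(ii) The set $\mathcal C$ is a closed convex $\operatorname{Ad}(G)$-invariant cone. If $T_N=\infty$ on a non-empty open set, then $N\in\mathcal C$.*

*(iii) If $G=G_1\times G_2$ and $\mathfrak g_{1,\mathbb C}\subseteq\mathfrak l$, then $P=G_{1,\mathbb C}\times P_2$ for a Stein $G_2$-domain $P_2$.*

**Proof.** The second assertions of (i) and (ii) follow from Lemma 2.3(i) and Lemma 2.2, since $P$ is connected. The first assertions follow from Lemma 2.4, applied to limits of one-parameter groups and to the Trotter product and commutator formulas. In (iii), the complete vector fields integrate to a right action of the simply connected group $G_{1,\mathbb C}$ [Pa57]. Take $P_2=p^{-1}(G_{2,\mathbb C})$. ∎

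**Proposition 2.6.** *Suppose that $\mathcal C=\{0\}$. Then the sets $U_c(y)$ are compact, the map*
$$\Phi:G\times U(y)\to P,\qquad(g,X)\mapsto ge^{iX}y,$$
*is a diffeomorphism, and $P$ is schlicht.*

**Proof.** We may assume $c\ge\varphi(y)$. If $U_c(y)$ is unbounded, then by Lemma 2.3(ii) it contains a ray $\mathbb R_+N$ with $N\ne0$. The points $(e^{itN}y)e^V$ then exist for all $t\ge0$ and $|V|<e^{-c}$. So $T_N=\infty$ near $y$, and $N\in\mathcal C$. This contradiction proves compactness.

Next we claim that for $X\in U(y)$ all real eigenvalues of $\operatorname{ad}X$ lie in $(-\pi,\pi)$. Otherwise, after shrinking $X$, we have $[X,E]=\pm\pi E$ with $0\neq E\in\mathfrak g$. Put $n_s=\exp(sE)$ and $X_s=\operatorname{Ad}(n_s)X=X\mp s\pi E$. Since $\operatorname{Ad}(\exp iX)E=-E$,
$$\exp(iX_s)=n_s\exp(iX)n_s^{-1}=n_s^2\exp(iX).$$
Consider the set of $s\in\mathbb R$ for which $e^{iX_s}y$ exists and equals $n_s^2e^{iX}y$. It is open and contains $0$. On this set $X_s\in U_c(y)$, where $c=\max\{\varphi(y),\varphi(e^{iX}y)\}$. Hence it is also closed. So $U_c(y)$ contains an affine line, contrary to compactness.

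The differential of $\Phi$ at $(g,X)$ is invertible if and only if $\sin(\operatorname{ad}X)/\operatorname{ad}X$ is. By the claim, $\Phi$ is a local diffeomorphism. It is also proper. Indeed, if $g_ne^{iX_n}y$ converges, then the $X_n$ lie in some $U_c(y)$, and projecting to $G_{\mathbb C}$ shows that the $g_n$ are bounded. So $\Phi$ is a covering of $P$.

Finally, let $\Phi(g,X)$ lie over $p(y)$. Then $\exp(iX)=g^{-1}$ is real, so $\exp(2iX)=\mathbf 1$. Thus $\operatorname{ad}X$ is diagonalizable with eigenvalues in $\pi\mathbb Z$. The claim gives $X=0$ and $g=\mathbf 1$. Hence $\Phi$ has degree one, and $y$ is the only point over $p(y)$. Since $y$ was arbitrary, $P$ is schlicht. ∎

**Proof of Theorem 2.1.** By (1.1) it suffices to prove (i) for a Stein $G$-domain $P$ over $G_{\mathbb C}$. The edge $\mathfrak g_1=\mathcal C\cap-\mathcal C$ is an ideal. Let $\mathfrak g_2$ be the complementary ideal. The cone $\mathcal C\cap\mathfrak g_2$ is pointed, so the $K$-average of a non-zero element of it would be a non-zero $K$-fixed vector. Hence $\mathcal C=\mathfrak g_1$. By Lemma 2.5 we have $\mathfrak g_{1,\mathbb C}\subseteq\mathfrak l$ and $P=G_{1,\mathbb C}\times P_2$. Proposition 2.6 applies to $P_2$. This proves (i) and (ii).

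For (iii), choose the norm $\operatorname{Ad}(S)$-invariant. Then $\varphi$ is an $S$-invariant function on $G\backslash D$ with compact sublevel sets. By (ii), any two points of $G\backslash D$ are joined in $G\backslash D$ by a unique geodesic $G\exp(itX)y$. Convexity will refer to these geodesics. Right translations map geodesics to geodesics.

By Zorn's lemma, a sublevel set of $\varphi$ contains a minimal non-empty compact convex $S$-invariant set $A$. We must show that $A$ is a point.

Every continuous convex function $f$ on $A$ is constant. To see this, note that $\int_Se^{f(as)}\,ds$ is convex and invariant. By minimality it equals its minimum on all of $A$. Hence each of the convex integrands is affine along geodesics, and in particular $e^f$ is. The logarithm of a non-constant affine function is strictly concave, so $f$ is constant.

Suppose that $A$ contains a geodesic $G\exp(isX)y$, $0\le s\le1$, with $X\ne0$. Put $g_t=y^{-1}\exp(itX)y$, and let $I\subseteq[0,\infty)$ be the largest interval containing $0$ on which $Ag_t\subseteq G\backslash D$. It is relatively open. For $t\in I$ the function $a\mapsto\varphi(ag_t)$ is convex on $A$. So $\varphi$ is constant on $Ag_t$, a set which contains $G\exp(i[t,t+1]X)y$. By overlapping these segments we see that the constant is $\varphi(y)$. Thus the sets $Ag_t$ stay in a compact subset of $G\backslash D$, and $I=[0,\infty)$. But then $\mathbb R_+X\subseteq U_{\varphi(y)}(y)$, a contradiction. ∎

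The next result completes the proof of Theorem A.

**Proposition 2.7.** *If $G$ has a Hermitian factor, then some left invariant domain in $G_{\mathbb C}$ has a non-schlicht envelope of holomorphy.*

**Proof.** Let $\mathcal D\subseteq\mathfrak p^+$ and $J$ belong to a Hermitian factor, and let $\ell\neq0$ be a linear form on $\mathfrak p^+$. Consider the pairs $(g,\lambda)$ such that $g^{-1}\overline{\mathcal D}\subseteq\mathfrak p^+\setminus\ker\ell$ and $\lambda$ is a continuous branch of $\arg\ell(g^{-1}v)$ on $\overline{\mathcal D}$. They form an equivariant covering of a left invariant open subset of $G_{\mathbb C}$.

The functions $\max\lambda$ and $r(g)=\operatorname{diam}(g^{-1}\mathcal D)/\operatorname{diam}\mathcal D$ are continuous and $G$-invariant. Put $\chi(r)=2\pi\max\{0,1+\log r\}$. The invariant open set
$$\{(g,\lambda):|\max\lambda-\chi(r(g))|<\pi\}$$
projects injectively to $G_{\mathbb C}$.

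For $w\in\mathfrak p^+$ put $g_{t,w}=\exp(-itJ)\exp(-w)$, so that $g_{t,w}^{-1}v=w+e^{-t}v$. Fix $w$ with $\ell(w)>\max_{\overline{\mathcal D}}|\ell|$. Our open set contains the path $g_{t,w(t)}$, $t\ge0$, where $w(t)=e^{i\chi(e^{-t})}w$. Let $D$ be the component containing this path. The function $F(g)=\log|\ell(g^{-1}0)|+i\lambda(0)$ is holomorphic on $D$, and
$$F(g_{0,w})=F(g_{1,w})+2\pi i.$$

For $g$ near $g_{2,w}$, the half-line $\exp(-itJ)g$, $t\ge0$, stays in $D$, because the sets $g^{-1}(e^{-t}\mathcal D)$ decrease. By Lemma 2.5(ii), $-J$ lies in the cone $\mathcal C$ of the envelope of $D$. So the path $g_{t,w}$, $0\le t\le1$, lifts to the envelope from $g_{0,w}\in D$. Along this lift $e^F=\ell(w)$, so the extension of $F$ is constant. The endpoint therefore lies over $g_{1,w}$ but differs from $g_{1,w}\in D$. ∎

## 3. The model domains

From now on, $\tau$ is a holomorphic involution of $G_{\mathbb C}$ commuting with conjugation. Its fixed group $H_{\mathbb C}$ is connected, and $Z=G_{\mathbb C}/H_{\mathbb C}$. We write $\mathfrak g_{\mathbb C}=\mathfrak h\oplus\mathfrak q$ for the complex $\pm1$-eigenspaces, and assume that $\mathfrak h$ contains no non-zero ideal. The space $Z$ is a product of *irreducible factors*, one for each minimal $\tau$-stable ideal of $\mathfrak g$.

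For $z=gH_{\mathbb C}$ put $\tau_z=\operatorname{Ad}(g)\tau\operatorname{Ad}(g)^{-1}$, with eigenspaces $\mathfrak h_z$ and $\mathfrak q_z$. Put $\gamma_z=\tau_z\tau_{\bar z}$. If $X\in\mathfrak g\cap\mathfrak q_z$ and $z'=\exp(iX)z$, then
$$\tau_{z'}=e^{2i\operatorname{ad}X}\tau_z,\qquad\gamma_{z'}=e^{4i\operatorname{ad}X}\gamma_z.\tag{3.1}$$
Taking annihilators for $\operatorname{Im}B$ gives
$$\mathfrak g+\mathfrak h_z=\{V\in\mathfrak g_{\mathbb C}:\operatorname{Im}B(V,\mathfrak g\cap\mathfrak q_z)=0\}.\tag{3.2}$$

A *frame* consists of a point $x\in Z$, a Cartan involution $\theta$ and subspaces $\mathfrak c\subseteq\mathfrak s\subseteq\mathfrak g$. We require that $\tau_x$ commutes with $\theta$ and with conjugation, that $\mathfrak c$ is maximal abelian in $\mathfrak s$, and that $\mathfrak s$ is given on each irreducible factor in one of two ways.

**(R)** $\tau_x=\theta$ and $\mathfrak s=\mathfrak p$.

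**(C)** $\mathfrak s=\mathfrak k\cap\mathfrak q_x$, and an element $J\in\mathfrak s$ with centralizer $\mathfrak k$ is chosen.

Case (R) is the Riemannian case. Case (C) is the compactly causal case, together with the compact case $J=0$. The roots $\alpha$ of $\mathfrak c$ in $\mathfrak g_{\mathbb C}$ are real in case (R) and imaginary in case (C).

Let $\Sigma_0$ consist of the real roots and of the forms $i\alpha$ with $\alpha$ imaginary and $\alpha(J)=0$. Let $\Sigma_1$ consist of the forms $i\alpha$ with $i\alpha(J)>0$. We identify $\mathfrak c$ with its dual by $-B(\cdot,\theta\,\cdot)$. Let $\mathcal W$ be the reflection group of $\Sigma_0$, and $C_{\min}$ the closed convex cone generated by $\Sigma_1$. Put
$$\Omega=\{X\in\mathfrak c:|\alpha(X)|<\tfrac\pi2\text{ for real roots }\alpha,\quad\beta(X)>0\text{ for }\beta\in\Sigma_1\}.$$
In the compactly causal case, $\Omega$ is the open cone $C_{\max}$.

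A non-empty open convex set $\omega\subseteq\Omega$ is *admissible* if it is $\mathcal W$-invariant, contains no affine line, and satisfies $\omega+C_{\min}\subseteq\omega$. Lines can occur only when there are compact factors. We put
$$D(\omega)=G\exp(i\omega)x.$$
In case (R) this is $\Xi(\omega)$. In the compactly causal case these are the Ol'shanskiĭ-type domains. If $Z$ is irreducible, the frame is of type (R) and $G$ is Hermitian, we also put $\Xi^\pm=G\exp(\mathfrak p^\pm)x$.

**Proposition 3.1.** *The sets $\Xi^\pm$, and $D(\omega)$ for admissible $\omega$, are Stein domains.*

For irreducible $Z$ this is essentially contained in the works quoted in the introduction. We give a proof because both of its ingredients are needed for the converse.

Let $K_x$ be the stabilizer of $x$ in $K$, and $K_x^0$ its identity component. By the theory of Riemannian symmetric pairs [He78], each $K_x^0$-orbit in $\mathfrak s$ meets $\mathfrak c$ in one $\mathcal W$-orbit, and $\mathcal W$ is induced by $K_x^0$. Moreover $K=K_x^0\exp(\mathfrak c\cap\mathfrak k)K_x^0$. Hence
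$$K_x=K_x^0F,\qquad F=K_x\cap\exp(\mathfrak c\cap\mathfrak k).\tag{3.3}$$

**Lemma 3.2.** *(i) The map $G\times_{K_x}\operatorname{Ad}(K_x)\Omega\to Z$, $[g,X]\mapsto g\exp(iX)x$, is a diffeomorphism onto an open set.*

*(ii) If $X_n$ stays in a compact subset of $\Omega$ and $g_n\exp(iX_n)x$ is bounded in $Z$, then $g_n$ is bounded in $G$.*

*(iii) If $Z$ is irreducible, $X\in\partial\Omega$ and $z=\exp(iX)x$, then $\mathfrak p\cap\mathfrak h_z\ne0$.*

**Proof.** We may assume that $Z$ is irreducible. Let $X\in\operatorname{Ad}(K_x)\Omega$ and $z=\exp(iX)x$. The fixed space of $\gamma_z=e^{4i\operatorname{ad}X}$ is the centralizer of $X$. On it $\tau_z=\tau_x$, and in case (C) it lies in $\mathfrak k_{\mathbb C}$. Hence $\mathfrak g\cap\mathfrak h_z\subseteq\mathfrak k$, and $\mathfrak g\cap\mathfrak q_z$ is the centralizer of $X$ in $\mathfrak s$. Since $B$ is definite on $\mathfrak s$, (3.2) shows that the map in (i) is a submersion.

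We now use a Kempf–Ness argument (cf. [AzLo99]). Let $\rho(z)=\|\tau_z\|^2$, with the Hilbert–Schmidt norm for the inner product $-B(V,\theta\overline{V'})$. This function is $K$-invariant. For $0\ne V\in\mathfrak p$, the function $t\mapsto\rho(\exp(tV)z)$ is a positive combination of real exponentials. It is strictly convex because $V\notin\mathfrak h_z$. Its derivative at $0$ is $2\operatorname{tr}(\operatorname{ad}V\,[\tau_z,\tau_z^*])$. This vanishes in case (R) because $\tau_z$ is unitary, and in case (C) because $\tau_z$ commutes with $\theta$.

So $V\mapsto\rho(\exp(V)z)$ has its only minimum on $\mathfrak p$ at $0$. It grows at least linearly, locally uniformly in $X$. This proves (ii).

Suppose that $g\exp(iX)x=\exp(iX')x$ with $X,X'\in\operatorname{Ad}(K_x)\Omega$. Both points minimize $\rho$ on their common orbit, so $g\in K$. Then
$$e^{2i\operatorname{ad}(\operatorname{Ad}(g)X)}\tau_{gx}=e^{2i\operatorname{ad}X'}\tau_x.$$
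We obtain $\operatorname{Ad}(g)X=X'$, by taking principal logarithms in case (R), and by uniqueness of the polar decomposition in case (C). Thus $gx=x$, which proves (i).

For (iii) in case (R), we have $\alpha(X)=\pi/2$ for some root $\alpha$. For a real root vector $E$ we get $E-\theta E\in\mathfrak p\cap\mathfrak h_z$. In case (C), some $i\alpha\in\Sigma_1$ vanishes at $X$. The sum of the root spaces for $\pm\alpha$ lies in $\mathfrak p_{\mathbb C}$ and is stable under conjugation. On it $\tau_z=\tau_x$ has a non-zero real fixed vector. ∎

Call $z\in Z$ *regular* if $\mathfrak c=\mathfrak g\cap\mathfrak q_z$ complexifies to a Cartan subspace of $\mathfrak q_z$, and $\gamma_z=e^{\operatorname{ad}\Lambda}$ with $\Lambda\in\mathfrak c_{\mathbb C}$ and $\lambda_\alpha:=e^{\alpha(\Lambda)}\neq1$ for all roots $\alpha$.

Regular points are dense. Indeed, let $A$ be the torus of a Cartan subspace of $\mathfrak q$ and $o$ the base point. The pairs $(gao,go)$ with $a\in A$ and all $a^{2\alpha}\ne1$ contain a Zariski open subset of $Z\times Z$ [Ri82]. This subset meets the maximal totally real submanifold $\{(z,\bar z)\}$ densely, and at such points $\gamma_z=\operatorname{Ad}(ga^2g^{-1})$.

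At a regular point we have
$$\mathfrak g_{\mathbb C}=\mathfrak m_{\mathbb C}\oplus\mathfrak c_{\mathbb C}\oplus\bigoplus_\alpha\mathfrak g^\alpha,\qquad\mathfrak m\subseteq\mathfrak g\cap\mathfrak h_z,\qquad\tau_z\mathfrak g^\alpha=\mathfrak g^{-\alpha}.$$
The next lemma is a version of the Levi form computations in [FeGe98], [Ge02] and [Mi09] that needs only one derivative.

**Lemma 3.3.** *Let $u$ be a $G$-invariant function near a regular point $z$. Suppose that $f(X)=u(\exp(iX)z)$, $X\in\mathfrak c$, is differentiable at $0$, with differential $B(\xi,\cdot)$, $\xi\in\mathfrak c$. Put*
$$\mathcal L(W)=iB(\xi,[W,\overline W]),\qquad W\in\mathfrak h_z.$$
*If $u$ is psh, then $\mathcal L\ge0$. If $u$ is smooth, $f$ is convex and $\mathcal L\ge0$, then the Levi form of $u$ at $z$ is positive semidefinite.*

**Proof.** By (3.2), the map $(g,X)\mapsto g\exp(iX)z$ is a submersion at $(\mathbf 1,0)$. So $u$ is differentiable at $z$, with $du(V\cdot z)=\operatorname{Im}B(\xi,V)$ for $V\in\mathfrak g_{\mathbb C}$. The Campbell–Hausdorff formula gives
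$$\exp(-\zeta\overline W-\bar\zeta W)\exp(\zeta\overline W)\exp(\bar\zeta W)=\exp\big(\tfrac12|\zeta|^2[\overline W,W]+O(|\zeta|^3)\big).$$
The first factor on the left lies in $G$, and the last fixes $z$. Therefore
$$u(\exp(\zeta\overline W)z)=u(z)+\tfrac12|\zeta|^2\mathcal L(W)+o(|\zeta|^2).$$
This proves the first assertion.

For the second, note that $T_zZ=\mathfrak c_{\mathbb C}\cdot z+\overline{\mathfrak h_z}\cdot z$. The formula for $du$ holds at all points $\exp(V)z$ with small $V\in\mathfrak c_{\mathbb C}$. Since $\overline W\perp\mathfrak c$, the first $\zeta$-derivatives of $u(\exp(V)\exp(\zeta\overline W)z)$ vanish at $\zeta=0$ for all such $V$. So the two summands of $T_zZ$ are orthogonal for the Levi form. On them it is given by the Hessian of $f$ and by $\mathcal L$. ∎

For $E\in\mathfrak g^\alpha$ and $W=E+\tau_zE$ we have
$$\mathcal L(W)=i\alpha(\xi)\,B(E-\tau_zE,\ \overline E+\overline{\tau_zE}).$$
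This vanishes if $\alpha$ is neither real nor imaginary. If $\alpha$ is real and $\tau_zE=\pm e^{-2it}\theta E$ for a Cartan involution $\theta$ and some $t\in\mathbb R$, then
$$\mathcal L(W)=\pm2\alpha(\xi)\sin(2t)\,\|E\|^2,\qquad\|E\|^2=-B(E,\theta\overline E).\tag{3.4}$$
If $\alpha$ is imaginary, then
$$B(\tau_zE,\overline{\tau_zE})=\lambda_\alpha^{-1}B(E,\overline E),\qquad\mathcal L(W)=i\alpha(\xi)(1-\lambda_\alpha^{-1})B(E,\overline E).\tag{3.5}$$

Now take a frame, and let $X\in\Omega$ lie on no root hyperplane. Then $z=\exp(iX)x$ is regular. The subspaces of $\mathfrak h_z$ belonging to different pairs $\pm\alpha$ are $\mathcal L$-orthogonal, and $\mathfrak m_{\mathbb C}$ lies in the radical. Write $f(X)=u(\exp(iX)x)$. Its gradient is $\xi$ on factors of type (R) and $-\xi$ on factors of type (C). So $\mathcal L\ge0$ at $z$ if and only if
$$\beta(X)\,\beta(\nabla f(X))\ge0\quad(\beta\in\Sigma_0),\qquad\beta(\nabla f(X))\le0\quad(\beta\in\Sigma_1).\tag{3.6}$$

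**Proof of Proposition 3.1.** The set $\Xi^\pm$ is the preimage of a bounded symmetric domain under $Z\to G_{\mathbb C}/K_{\mathbb C}\exp\mathfrak p^\pm$. It is a closed submanifold of the product of $Z$ with that domain, hence Stein.

Let $\omega$ be admissible, with support function $h$, and put
$$f(X)=\int_{\mathfrak c}e^{\langle\eta,X\rangle-h(\eta)}\,d\eta,\qquad X\in\omega.$$
This function is smooth, convex and $\mathcal W$-invariant, and it does not increase along $C_{\min}$. So it satisfies (3.6).

Since $\omega$ contains no line, the cone $\{h<\infty\}$ has interior points. At a point $X\in\partial\omega$ with outer normal $\eta_0$, the integrand does not decrease in the direction $\eta_0$, so the integral diverges. By Fatou's lemma, $f\to\infty$ at $\partial\omega$.

By Lemma 3.2(i) and the smooth Chevalley theorem [Da82], $u(g\exp(iX)x)=f(X)$ defines a smooth function on the domain $D(\omega)$. By Lemma 3.3 and continuity, $u$ is psh.

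Suppose that $z_n=g_n\exp(iX_n)x$ converges in $Z$ and $u(z_n)$ is bounded. The eigenvalues $e^{4i\alpha(X_n)}$ of $\gamma_{z_n}$ are bounded, and $\Omega$ is bounded on factors of type (R). So $X_n$ is bounded, and therefore stays in a compact subset of $\omega$. By Lemma 3.2(ii), the limit of $z_n$ lies in $D(\omega)$. Thus $u\to\infty$ at $\partial D(\omega)$. Adding a strictly psh exhaustion of $Z$ to $u$ gives one of $D(\omega)$. ∎

## 4. The classification

**Theorem 4.1.** *Let $Y$ be a Stein $G$-domain over $Z$. Then there is a decomposition $Z=Z'\times Z_1\times\dots\times Z_m$, with irreducible $Z_j$, such that*
$$Y=Y'\times D_1\times\dots\times D_m.$$
*Each $D_j$ is $Z_j$ or a domain $\Xi^\pm\subseteq Z_j$. The factor $Y'$ is a finite covering of $D(\omega)$, for some frame of $Z'$ and some admissible $\omega$. (We allow $m=0$, and $Z'$ may be a point.)*

*Moreover, $Y$ is schlicht if $K_x$ is connected, or if some point of $Y$ has the same stabilizer in $G$ as its image in $Z$.*

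Together with Proposition 3.1 this gives Theorem B(i). Let $P$ be the pull-back (1.1) of $Y$. Its algebra $\mathfrak l$ contains $\mathfrak h$. We first treat the case where it is larger.

**Lemma 4.2.** *Let $Z$ be irreducible and $\mathfrak l\ne\mathfrak h$. Either $\mathfrak l=\mathfrak g_{\mathbb C}$ and $Y=Z$, or $\mathfrak l$ is the Lie algebra of a proper parabolic subgroup $Q$. In the second case $Y$ is a domain $\Xi^\pm$, and it is the preimage of an open $G$-orbit in $G_{\mathbb C}/Q$.*

**Proof.** If $\mathfrak l=\mathfrak g_{\mathbb C}$, then $Y=Z$ by Lemma 2.5(iii).

Suppose that $\mathfrak g_{\mathbb C}$ has a proper minimal $\tau$-stable ideal $\mathfrak g_1\neq0$. Then $\mathfrak g_{\mathbb C}=\mathfrak g_1\oplus\overline{\mathfrak g_1}$. Let $y\in P$ lie over $(a,b)$, and take $0\ne V\in\operatorname{Ad}(a)(\mathfrak h\cap\mathfrak g_1)$. The identity
$$(a,\exp(\zeta\overline V)b)=\exp(\bar\zeta V+\zeta\overline V)\cdot(a,b)\cdot\exp(-\bar\zeta\operatorname{Ad}(a)^{-1}V)$$
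shows that this curve lifts, by the actions of $G$ and $H_{\mathbb C}$. So $\operatorname{Ad}(b)^{-1}\overline V\in\mathfrak l$. As $b$ varies in an open set, these vectors span a non-zero ideal in $\overline{\mathfrak g_1}$. Since $\mathfrak l$ is $\tau$-stable, $\overline{\mathfrak g_1}\subseteq\mathfrak l$. By symmetry $\mathfrak l=\mathfrak g_{\mathbb C}$.

In the remaining case we use the standard structure of irreducible symmetric pairs. A subalgebra strictly between $\mathfrak h$ and $\mathfrak g_{\mathbb C}$ exists only if $\mathfrak g_{\mathbb C}$ is simple. It is then parabolic, with Levi factor $\mathfrak h$ and abelian nilradical $\mathfrak l\cap\mathfrak q$. The group $Q=H_{\mathbb C}\ltimes\exp(\mathfrak l\cap\mathfrak q)$ acts on $P$. So $P$ and $Y$ are pull-backs of the $G$-domain $Y_0=P/Q$ over $G_{\mathbb C}/Q$.

By [Wo69], the open $G$-orbits in $G_{\mathbb C}/Q$ have dense union, and each contains a point $v$ for which $Kv=K_{\mathbb C}v$ is a flag manifold. Suppose that such a point $v=gQ$ lies in the image of $Y_0$. The orbit $Kv$ is simply connected, so it lifts to $Y_0$. Hence all curves $\exp(\zeta V)v$ with $V\in\mathfrak k_{\mathbb C}$ lift. Lemma 2.5(i) gives $\mathfrak k_{\mathbb C}\subseteq\operatorname{Ad}(g)\mathfrak l$. Thus $\mathfrak g$ is Hermitian, and the isotropy algebra of $v$ is $\mathfrak k_{\mathbb C}+\mathfrak p^\pm$.

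Fix one such $v$, and choose signs so that its isotropy algebra is $\mathfrak k_{\mathbb C}+\mathfrak p^-$. Over $\mathcal D=Gv$ the domain $Y_0$ is a covering, and $\exp(itJ)\mathcal D\subseteq\mathcal D$ for $t\ge0$. By Lemma 2.5(ii), $J\in\mathcal C$.

A second open orbit in the image would contain a point $v'$ with isotropy algebra $\mathfrak k_{\mathbb C}+\mathfrak p^+$. For $V\in\mathfrak p^-$ we have
$$\exp(itJ)\exp(V)v'=\exp(e^tV)v'.$$
So the map $V\mapsto\exp(V)v'$, which lifts near $0$, would lift on all of $\mathfrak p^-$. By Lemma 2.5(i), $\mathfrak p^-$ would fix $v'$, which is false.

Hence the image of $Y_0$ is an open subset of $\overline{\mathcal D}$, and so equals $\mathcal D$. As $\mathcal D$ is simply connected, $Y_0=\mathcal D$. Levi factors of a parabolic subgroup are conjugate, so some $x\in Z$ over $v$ has stabilizer $K_{\mathbb C}$. Then $Y=G\exp(\mathfrak p^-)x$. ∎

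**Lemma 4.3.** *Let $\mathfrak l=\mathfrak h$. Then $G$ acts properly on $Y$, and there is a continuous $G$-invariant psh function $u:Y\to\mathbb R$ with the following property. Let $y\in Y$ and let $\mathfrak c\subseteq\mathfrak g\cap\mathfrak q_{\pi(y)}$ be abelian. Then*
$$\omega(y)=\{X\in\mathfrak c:e^{iX}y\text{ exists}\}$$
*is convex and contains no affine line. The function $f(X)=u(e^{iX}y)$ is convex, and its sublevel sets are closed in $\mathfrak c$.*

**Proof.** Choose the norm on $\mathfrak g_{\mathbb C}$ invariant under a maximal compact subgroup of $H_{\mathbb C}$. On $P$ put
$$\mu=\inf\{\psi_V:V\in\mathfrak q,\ |V|=1\}.$$
We claim that $\mu$ is locally bounded below. Otherwise $\psi_{V_n}(w_n)\to-\infty$ with $w_n\to w$ in $P$ and unit vectors $V_n\to V$ in $\mathfrak q$. Lemmas 2.3(i) and 2.4 give $R_V(w)=\infty$. Then $V\in\mathfrak l\cap\mathfrak q=0$, a contradiction.

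For $h\in H_{\mathbb C}$ we have $\psi_V(wh)=\psi_{\operatorname{Ad}(h)V}(w)$. Hence
$$\varphi(wh)\ge\mu(w)+\log\|\operatorname{Ad}(h)|_{\mathfrak q}\|,\qquad\varphi(w)\le\varphi(wh)+\log\|\operatorname{Ad}(h)^{-1}\|.\tag{4.1}$$
The homomorphism $H_{\mathbb C}\to\mathrm{SO}(\mathfrak q)$ is algebraic with finite kernel. So $h\mapsto\|\operatorname{Ad}(h)|_{\mathfrak q}\|$ is proper. It follows that
$$u(wH_{\mathbb C})=\min_{h\in H_{\mathbb C}}\varphi(wh)$$
is attained on a compact set of $h$, locally uniformly in $w$. Thus $u$ is finite, continuous and $G$-invariant. It is psh by the minimum principle.

Suppose that $g_nw_n=w_n'h_n$, with $w_n$ and $w_n'$ in a compact subset of $P$. Then $\varphi(w_n'h_n)=\varphi(w_n)$ is bounded. By (4.1) $h_n$ is bounded, and hence so is $g_n$. This proves properness.

Let $w\in P$ lie over $y$. The convexity statements follow from Lemma 2.3(iii). If the open convex set $\omega(y)$ contained an affine line, it would contain a line $\mathbb RX$. Lemma 2.5(i) would then give $\operatorname{Ad}(p(w))^{-1}X\in\mathfrak l\cap\mathfrak q=0$.

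Finally, the convex functions $X\mapsto\psi_V(e^{iX}w)$, for unit vectors $V\in\mathfrak q$, are uniformly bounded above near $0$ and below at $0$. So $\mu(e^{iX}w)$ is bounded below on bounded subsets of $\omega(y)$. If $X_n\to X$ and $f(X_n)$ is bounded above, then (4.1) shows that $\varphi(e^{iX_n}w)$ is bounded above. By Lemma 2.3(ii), $X\in\omega(y)$. ∎

The gradient of $f$ may lie on root hyperplanes. The following lemma deals with this.

**Lemma 4.4.** *Let $\Delta$ be an irreducible root system, possibly non-reduced, and let $\xi$ be a vector on which not all roots vanish. Let $n:\Delta\to\mathbb R$ be odd. Suppose that $n_\alpha+n_\beta+n_\gamma=0$ whenever $\alpha+\beta+\gamma=0$ and these three roots do not all vanish on $\xi$. Then $n$ is the restriction of a linear form.*

**Proof.** Let $\alpha+\beta+\gamma=0$, with all three roots vanishing on $\xi$. The span of the roots not vanishing on $\xi$ is Weyl group invariant, so it is the whole space. Hence there is a root $\eta$ with $\eta(\xi)\ne0$ and $(\eta,\alpha)<0$. We may assume that $(\eta,\gamma)>0$. Then $\eta+\alpha$ and $\eta-\gamma$ are roots. The hypothesis applies to the triples
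$$(\eta,\ \alpha,\ -\eta-\alpha),\qquad(\eta+\alpha,\ \beta,\ \gamma-\eta),\qquad(\eta-\gamma,\ \gamma,\ -\eta).$$
Adding the three relations gives $n_\alpha+n_\beta+n_\gamma=0$. So $n$ is additive, and it is linear by induction on the height. ∎

**Proposition 4.5.** *Let $\mathfrak l=\mathfrak h$. Let $y\in Y$ lie over a regular point $z$, and put $\mathfrak c=\mathfrak g\cap\mathfrak q_z$. Then $\mathfrak c$ belongs to a frame whose base point has the form $x=\exp(-iX_0)z$, with $X_0\in\mathfrak c$ and $X_0+\omega(y)\subseteq\Omega$.*

**Proof.** Call $X\in\omega(y)$ *good* if $f$ is differentiable at $X$ and $\lambda_\alpha e^{4i\alpha(X)}\ne1$ for all roots $\alpha$. Almost every $X$ is good. For good $X$ the point $\exp(iX)z$ is regular, with the same $\mathfrak c$. Lemma 3.3 gives a vector $\xi=\xi(X)$ for which $\mathcal L\ge0$ at that point. We will use the following fact repeatedly.

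$(*)$ *For every root $\alpha$ there is a good $X$ with $\alpha(\xi(X))\neq0$.*

Otherwise $f$ would be constant in some direction. Since its sublevel sets are closed, $\omega(y)$ would then contain a line.

*Step 1: the types of the roots.* Suppose that $\alpha$ is neither real nor imaginary. Take $X$ as in $(*)$ and put $z'=\exp(iX)z$. For $0\ne E\in\mathfrak g^\alpha$, the vector $W=E+\tau_{z'}E$ is isotropic for the semidefinite form $\mathcal L$. So it lies in the radical, which means $[\xi,W]\perp\overline{\mathfrak h_{z'}}$. Thus
$$\alpha(\xi)(E-\tau_{z'}E)=[\xi,W]\in\mathfrak q_{z'}\cap\overline{\mathfrak q_{z'}}=\mathfrak c_{\mathbb C},$$
which is impossible. Hence every root is real or imaginary.

The sum of a real and an imaginary root is therefore not a root. So the real and the imaginary root spaces generate commuting ideals, stable under $\tau$ and under conjugation. On each irreducible factor, all roots thus have the same type. The same argument then shows that the root system of each factor is irreducible.

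The algebra $\mathfrak m$ fixes $y$, so by properness it lies in the Lie algebra of a compact subgroup. In the next two steps we work on one irreducible factor. All algebraic data refer to this factor, while good points are still taken in $\omega(y)$.

*Step 2: real roots.* Choose $\theta$ with $\mathfrak c\subseteq\mathfrak p$. Then $\mathfrak m$ is $\theta$-stable and consists of elliptic elements. So $\mathfrak m\subseteq\mathfrak k$, and $\mathfrak c$ is maximal abelian in $\mathfrak p$. Let $\mathfrak b\subseteq\mathfrak m$ be maximal abelian. The automorphism $\tau_z\theta$ fixes the Cartan subalgebra $(\mathfrak b+\mathfrak c)_{\mathbb C}$ pointwise. Hence
$$\tau_z\theta=\varepsilon\,e^{2\operatorname{ad}(X_1+iX_0)},\qquad\varepsilon=e^{\operatorname{ad}V},\quad V\in\mathfrak b_{\mathbb C},\quad X_0,X_1\in\mathfrak c.$$
Conjugation by $\theta$ inverts $\tau_z\theta$. This gives $\varepsilon^2=1$, and so $V\in\mathfrak b$. Replace $\theta$ by the Cartan involution $e^{2\operatorname{ad}X_1}\theta$. Then $\tau_z=e^{2i\operatorname{ad}X_0}\varepsilon\theta$.

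At good points $\sin2\alpha(X_0+X)\ne0$. By (3.4) and $(*)$, $\varepsilon$ cannot have both eigenvalues on one root space. The root spaces of the simple roots and their negatives generate $\mathfrak g_{\mathbb C}$ together with $(\mathfrak m+\mathfrak c)_{\mathbb C}$. So $\varepsilon\in e^{2i\operatorname{ad}\mathfrak c}$, and after changing $X_0$ we may assume $\varepsilon=1$.

Take a good $X$ for which $\xi$ has a non-zero component in our factor. Let $n_\alpha\in(-\frac\pi2,\frac\pi2)\setminus\{0\}$ be congruent to $\alpha(X_0+X)$ modulo $\pi$. By (3.4), $\alpha(\xi)n_\alpha\ge0$.

If $\alpha+\beta+\gamma=0$, then $n_\alpha+n_\beta+n_\gamma\in\pi\mathbb Z$. This sum vanishes unless its three terms have the same sign. In that case $\alpha(\xi)$, $\beta(\xi)$, $\gamma(\xi)$ are all $\ge0$ or all $\le0$, so they all vanish. By Lemma 4.4, $n_\alpha=\alpha(X')$ for some $X'\in\mathfrak c$.

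Replacing $X_0$ by $X'-X$ does not change $e^{2i\operatorname{ad}X_0}$. Now $x=\exp(-iX_0)z$ satisfies $\tau_x=\theta$, and $X_0+X\in\Omega$. This is a frame of type (R).

*Step 3: imaginary roots.* By (3.5) and $(*)$, the non-degenerate Hermitian form $B(E,\overline E)$ is definite on each $\mathfrak g^\alpha$. It has the same sign on $\mathfrak g^{-\alpha}=\overline{\mathfrak g^\alpha}$. The first formula in (3.5) therefore gives $\lambda_\alpha>0$. So $\lambda_\alpha=e^{4i\alpha(X_0)}$ for some $X_0\in\mathfrak c$ and all $\alpha$. The point $x=\exp(-iX_0)z$ has $\gamma_x=1$, which means that $\tau_x$ commutes with conjugation.

The algebra $\mathfrak m+\mathfrak c$ is compactly embedded. Choose $\theta$ with $\mathfrak m+\mathfrak c\subseteq\mathfrak k$. By definiteness, each $\mathfrak g^\alpha+\mathfrak g^{-\alpha}$ lies in $\mathfrak k_{\mathbb C}$ or in $\mathfrak p_{\mathbb C}$. Call $\alpha$ compact or non-compact accordingly. It follows that $\theta$ commutes with $\tau_x$.

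Take a good $X$ for which $\xi$ has a non-zero component in our factor, and put $X'=X_0+X$. By (3.5), the product $i\alpha(\xi)\cdot i\alpha(X')$ is $\le0$ for compact $\alpha$ and $\ge0$ for non-compact $\alpha$. Put $n_\alpha=0$ for compact $\alpha$, and $n_\alpha=\operatorname{sign}i\alpha(X')$ otherwise.

Let $\alpha+\beta+\gamma=0$. Since $[\mathfrak g^\alpha,\mathfrak g^\beta]\ne0$, either none or two of these roots are non-compact. So $n_\alpha+n_\beta+n_\gamma=0$, unless two non-compact roots have the same sign at $X'$. In that case the compact root has the opposite sign. Then $i\alpha(\xi)$, $i\beta(\xi)$, $i\gamma(\xi)$ are all $\ge0$ or all $\le0$, so they all vanish.

Lemma 4.4 now gives $J\in\mathfrak c$ with $i\alpha(J)=n_\alpha$. Its centralizer is $\mathfrak k$. This is a frame of type (C), and $X_0+X\in\Omega$.

*Step 4.* We have found a frame on every factor. The projection of the connected set $X_0+\omega(y)$ to the $j$-th factor meets $\Omega_j$. It cannot meet $\partial\Omega_j$: by Lemma 3.2(iii), a point of $Y$ would then have non-compact stabilizer. Hence $X_0+\omega(y)\subseteq\Omega$. ∎

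**Proof of Theorem 4.1.** The $\mathfrak h$-module $\mathfrak q$ is completely reducible and has no trivial summand. So the parts of $\mathfrak q$ in different irreducible factors have no common constituent, and $\mathfrak l=\bigoplus\mathfrak l_j$ splits along the factors.

Suppose that $\mathfrak l_1\ne\mathfrak h_1$, and write $Z=Z_1\times Z''$. The components of the sets $\pi^{-1}(Z_1\times\{z''\})$ are Stein $G_1$-domains over $Z_1$. By Lemma 2.5(i), they all have the algebra $\mathfrak l_1$. By Lemma 4.2 they are schlicht, and their possible images are disjoint open sets. Since $Y$ is connected, they all have the same image $D_1$. Lifting paths in $D_1$ from a fixed point $z_1$ gives
$$Y=D_1\times\pi^{-1}(\{z_1\}\times Z'').$$
By induction we may therefore assume that $\mathfrak l=\mathfrak h$.

Take $y$ over a regular point, and the frame of Proposition 4.5. Put $\omega=X_0+\omega(y)$. For $X\in\omega$ put $y(X)=e^{i(X-X_0)}y$, and write now $f(X)=u(y(X))$. The locally Lipschitz function $f$ satisfies (3.6) almost everywhere. So $f$ does not increase in the directions $\beta\in\Sigma_1$, nor when one moves perpendicularly towards a hyperplane $\ker\beta$ with $\beta\in\Sigma_0$. As the sublevel sets are closed in $\mathfrak c$, these motions never leave $\omega$.

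Thus $\omega+C_{\min}\subseteq\omega$, and each sublevel set is stable under the orthogonal projections onto the hyperplanes $\ker\beta$, $\beta\in\Sigma_0$. The point $X_1$ of minimal norm in a non-empty sublevel set therefore lies on all these hyperplanes. It is zero on factors of type (R) and central in $\mathfrak k$ on factors of type (C).

Consequently $K_x$ fixes $\exp(iX_1)x$, and $K_x^0$ fixes $y_1=y(X_1)$. By convexity, $\omega(y_1)=\omega-X_1$. Since $ke^{iX}y_1=e^{i\operatorname{Ad}(k)X}y_1$ for $k\in K_x^0$, the set $\omega$ is $\mathcal W$-invariant. So it is admissible, and we obtain a continuous map
$$\Phi:G\times_{K_x^0}\operatorname{Ad}(K_x)\omega\to Y,\qquad[g,X]\mapsto ge^{i(X-X_1)}y_1.$$
By Lemma 3.2(i), $\pi\circ\Phi$ is a finite covering of $D(\omega)$. In particular, the image $G\,y(\omega)$ of $\Phi$ is open.

The image is also closed. Let $g_ny(X_n)$ converge in $Y$. Then $f(X_n)$ is bounded, and $X_n$ is bounded by the eigenvalue argument in the proof of Proposition 3.1. So a subsequence of $X_n$ converges in $\omega$. By properness, a further subsequence of $g_n$ converges.

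Hence $\Phi$ is surjective. It follows that $\pi:Y\to D(\omega)$ is proper, and so it is a finite covering.

If $K_x$ fixes $y_1$, then $\Phi$ factors through $G\times_{K_x}\operatorname{Ad}(K_x)\omega\cong D(\omega)$, and $Y$ is schlicht. This holds when $K_x$ is connected. Suppose instead that some point of $Y$ has the same stabilizer as its image. We may take this point to be $y(X)$. The group $F$ of (3.3) fixes $\exp(iX)x$, so it fixes $y(X)$. As $F$ centralizes $\mathfrak c$, it also fixes $y_1$. Thus $K_x=K_x^0F$ fixes $y_1$. ∎

## 5. Applications

We begin with Theorem B(ii).

**Theorem 5.1.** *The envelope of holomorphy of a $G$-invariant domain $D\subseteq Z$ is schlicht. It is the smallest domain containing $D$ among the products $D(\omega)\times D_1\times\dots\times D_m$ of Theorem 4.1.*

**Proof.** The envelope is a Stein $G$-domain. The points of $D$ have the same stabilizers in it as in $Z$, so it is schlicht by Theorem 4.1. It lies in every Stein domain containing $D$, and all the listed products are Stein by Proposition 3.1. ∎

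For many symmetric spaces this is a global Hartogs theorem.

**Corollary 5.2.** *Let $Z$ be irreducible, and let $G$ be non-compact without Hermitian factor. If $H_{\mathbb C}$ is not conjugate to $K_{\mathbb C}$, then every holomorphic function on a non-empty invariant domain extends holomorphically to $Z$.*

**Proof.** There is no frame, so the only invariant Stein domain is $Z$. ∎

Next we return to the setting of [GiKr02]. The following confirms the expectation of [GeIa13] and identifies the finitely many exceptions.

**Corollary 5.3.** *Let $G/K$ be irreducible and non-compact. Up to the right action of the finite group $N_{G_{\mathbb C}}(K_{\mathbb C})/K_{\mathbb C}$, the proper invariant Stein domains in $G_{\mathbb C}/K_{\mathbb C}$ are:*

*(i) the domains $\Xi(\omega)$ around $G/K$;*

*(ii) the domains $\Xi^\pm$, if $G/K$ is Hermitian;*

*(iii) the Ol'shanskiĭ-type domains, which occur only if $G/K$ is Hermitian of tube type.*

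**Proof.** Cartan involutions are conjugate under $G$. So we may assume that the base point of a frame of type (R) has stabilizer $K_{\mathbb C}$. This gives (i) and (ii).

For a frame of type (C), $G$ is Hermitian. The center of $\mathfrak h_x\cong\mathfrak k_{\mathbb C}$ is spanned by an element $V$ of $\mathfrak k$ or of $\mathfrak p$. If $V\in\mathfrak k$, then $\tau_x\in e^{\mathbb R\operatorname{ad}V}$ would fix $J$, whereas $\tau_xJ=-J$. So $V\in\mathfrak p$, and $V$ defines a real $3$-grading of $\mathfrak g$. A Hermitian algebra has such a grading only if it is of tube type (cf. [HiÓl97]). ∎

The group case, studied in [FeGe98], takes the following form.

**Corollary 5.4.** *Let $G$ be simple and non-compact. Proper $G$-bi-invariant Stein domains in $G_{\mathbb C}$ exist only if $G$ is Hermitian. They are the sets $G\exp(i\omega)Gx$ with $x\in N_{G_{\mathbb C}}(G)$. Here $\omega$ is a non-empty open convex subset of one of the two cones $C_{\max}$ in a Cartan subalgebra of $\mathfrak k$, invariant under the Weyl group of $K$ and stable under the corresponding cone $C_{\min}$.*

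**Proof.** Apply Theorem 4.1 and Proposition 3.1 to $G\times G$ acting on $Z=G_{\mathbb C}$. The involution $\tau_x$ commutes with conjugation exactly when $x$ normalizes $G$. After right translation we may take $x=\mathbf 1$. Then $\tau_x$ is the flip, which is not a Cartan involution. It belongs to a frame of type (C) exactly when $G$ is Hermitian, and then $\mathfrak c$ is an antidiagonal Cartan subalgebra of $\mathfrak k$. ∎

Finally, the tube theorem settles the existence question for homogeneous spaces that need not be symmetric.

**Corollary 5.5.** *Let $G$ be simple, non-compact and not Hermitian, and let $L\subseteq G_{\mathbb C}$ be a connected reductive algebraic subgroup. Then $G_{\mathbb C}/L$ contains a proper $G$-invariant Stein domain if and only if $L$ is conjugate to a subgroup of $K_{\mathbb C}$. Every such domain contains a totally real $G$-orbit with compact stabilizer.*

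**Proof.** Let $S$ be a maximal compact subgroup of $L$. Apply Theorem 2.1(iii) to the preimage of the domain in $G_{\mathbb C}$. We find a point $y$ in it with $ySy^{-1}\subseteq G$, and after a left translation we may assume $ySy^{-1}\subseteq K$. Then $yLy^{-1}\subseteq K_{\mathbb C}$ is stable under conjugation, with real points $ySy^{-1}$. So the $G$-orbit of $yL$ is totally real and has compact stabilizer.

Conversely, if $L\subseteq K_{\mathbb C}$, then the preimage of $\Xi$ in $G_{\mathbb C}/L$ is a proper invariant Stein domain. ∎
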